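\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

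\begin{document}

\title[Failure of strong cosmic censorship]{Failure of strong cosmic censorship for charged black holes in de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{83C75, 83C57, 35L72, 35P25}
\keywords{Strong cosmic censorship, Cauchy horizon, Einstein--Maxwell equations, resonances, normally hyperbolic trapping}

\begin{abstract}
We study the Einstein--Maxwell equations with positive cosmological constant near Reissner--Nordstr\"om--de Sitter black holes, without symmetry assumptions. For every $k$ we find a non-empty open set of smooth initial data on $\Sph^1\times\Sph^2$ whose maximal globally hyperbolic developments extend across a Cauchy horizon as $C^k$ solutions of the equations. Strong cosmic censorship for smooth data thus fails for this system in every class of finite regularity. The main step makes quantitative the exponential decay provided by the framework of Hintz and Vasy: near the parameters at which all three horizons merge, non-linear perturbations decay, in a suitable gauge, at a rate exceeding any given multiple of the surface gravity of the Cauchy horizon.
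\end{abstract}

\maketitle

\section{Introduction}

We study perturbations of charged black holes in an expanding universe, and ask whether the initial data determine everything that happens inside them. According to Penrose's strong cosmic censorship conjecture they do: the maximal globally hyperbolic development of generic data should be inextendible. We prove that, for smooth data, this is false for the Einstein--Maxwell equations with $\Lambda>0$, even if one only admits extensions which are $C^k$ and solve the equations. The starting point is the method of Hintz and Vasy \cite{HV16} for quasilinear wave equations on asymptotically Kerr--de Sitter spaces, which led to the non-linear stability of slowly rotating black holes \cite{HV18,H18}. It gives decay like $e^{-\alpha t}$ for a small, unspecified $\alpha>0$. The fate of the Cauchy horizon, however, depends on the size of $\alpha$. We obtain a lower bound on the non-linear decay rate, and show that it overcomes the blue-shift at the Cauchy horizon.

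The equations, for a metric $g$ of signature $(-,+,+,+)$ and a $2$-form $F$, are
\begin{equation}\label{EqEM}
 \Ric(g)-\Lambda g=2T,\quad dF=0,\quad d{*}F=0,\qquad
 T_{ij}=F_{il}F_j{}^l-\tfrac14 g_{ij}F_{lm}F^{lm}.
\end{equation}
An initial data set is a $3$-manifold carrying a metric, a second fundamental form, and electric and magnetic fields, subject to the constraint equations. Smooth data have a maximal globally hyperbolic development $(\cM,g,F)$ \cite{CBG,Rin}. A \emph{$C^k$ extension} of it is a connected smooth Hausdorff $4$-manifold containing $\cM$ as a proper open subset, on which $(g,F)$ continues as a $C^k$ \emph{solution of \eqref{EqEM}}.

With $\mathring g$ the round metric on $\Sph^2$, the Reissner--Nordstr\"om--de Sitter (RNdS) solution with parameters $b_0=(M,Q)$ is
\[
 g_{b_0}=-f\,dt^2+f^{-1}dr^2+r^2\mathring g,\quad F_{b_0}=\frac{Q}{r^2}\,dt\wedge dr,\quad
 f=1-\frac{2M}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}{3}.
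\]
It is \emph{subextremal} if $f$ has three positive roots $r_C<r_e<r_c$. These are the radii of the Cauchy, event and cosmological horizons. The surface gravity of the Cauchy horizon is $\kappa_C=|f'(r_C)|/2$. In terms of a suitable time function $t_*=t-h(r)$, the solution extends across the future event and cosmological horizons to
\[
 \Omega_\eta=[0,\infty)_{t_*}\times\cX_\eta,\qquad \cX_\eta=[r_e-\eta,r_c+\eta]_r\times\Sph^2,
\]
where $\eta>0$ is small and fixed once $b_0$ is. Let $\Sigma_0=\{0\}\times\cX_\eta$. Our main result is:

\begin{thmi}\label{ThmMain}
Let $\Lambda>0$ and let $k\geq 2$ be an integer. There are subextremal RNdS parameters $b_0$ and an integer $s$ with the following property. Suppose a smooth initial data set for \eqref{EqEM} contains a copy of $\Sigma_0$ on which it is sufficiently close in $H^s$ to the data of $(g_{b_0},F_{b_0})$. Then its maximal globally hyperbolic development has a $C^k$ extension.

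In particular, the space of smooth initial data on $\Sph^1\times\Sph^2$ has a non-empty open subset all of whose elements have a $C^k$-extendible maximal development.
\end{thmi}

The second statement follows from the first: the globally hyperbolic part of the maximally extended RNdS spacetime is periodic in space, and its quotient has a Cauchy hypersurface $\Sph^1\times\Sph^2$ containing $\Sigma_0$. Inextendibility therefore does not even hold for a dense set of smooth data. This refutes the $C^2$ formulation of the conjecture for \eqref{EqEM}, and with it the $C^0$ formulation and Christodoulou's formulation in terms of square integrable Christoffel symbols.

The black hole in Theorem~\ref{ThmMain} depends on $k$, and we make no claim about $C^\infty$ extensions. Nor do we say anything about $\Lambda=0$, the vacuum equations, or rough data; for the latter, the linear results of Dafermos and Shlapentokh-Rothman \cite{DSR} point in the opposite direction.

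We next describe the decay result behind Theorem~\ref{ThmMain}. Perturbations of RNdS settle down to a Kerr--Newman--de Sitter (KNdS) solution $(g_b,F_b)$, where $b$ comprises mass, angular momentum, and electric and magnetic charge. For $b$ near $b_0$ these solutions are defined on $\Omega_\eta$, are independent of $t_*$, and depend smoothly on $b$; see \cite{H18}. We write $u=O(e^{-\gamma t_*})$ if $e^{\gamma t_*}u$ is bounded for large $t_*$ \emph{together with all its derivatives}. We say that a solution $(g,F)$ on $\Omega_\eta$ \emph{decays to $b$ at rate $\gamma$} if there is an embedding $\Phi\colon[T,\infty)\times\cX_{\eta/2}\to\Omega_\eta$, differing from the inclusion by $O(e^{-ct_*})$ for some $c>0$, such that
\[
 \Phi^*g-g_b=O(e^{-\gamma t_*}),\qquad \Phi^*F-F_b=O(e^{-\gamma t_*}).
\]

\begin{thmi}\label{ThmDecay}
Let $\delta>0$ be sufficiently small, and then $\eps>0$ sufficiently small. Let $b_0$ be the RNdS parameters with
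\[
 r_C=(1-\delta\eps)r_e,\qquad r_c=(1+\eps)r_e .
\]
There is an integer $s$ such that smooth data on $\Sigma_0$ which are close enough in $H^s$ to those of $b_0$ have a development on $\Omega_\eta$ which decays to some $b$ at rate
\[
 \gamma=\frac{\eps^2}{10\,r_e}=\frac{3+O(\eps)}{10\,\delta(1+\delta)}\,\kappa_C .
\]
Moreover, $b\to b_0$ as the data tend to those of $b_0$.
\end{thmi}

We now turn to earlier work. That $\Lambda>0$ might stabilize the Cauchy horizon was suggested by Mellor and Moss \cite{MM} and disputed by Brady, Moss and Myers \cite{BMM}. Cardoso, Costa, Destounis, Hintz and Jansen \cite{CCDHJ} found numerically that scalar waves on near-extremal RNdS decay fast enough to have finite energy at the Cauchy horizon. The work closest to ours is that of Dias, Reall and Santos \cite{DRS}. From numerical and approximate computations of quasinormal modes, they concluded that solutions of the \emph{linearized} Einstein--Maxwell equations have any prescribed finite regularity at the Cauchy horizon of a sufficiently large near-extremal black hole. The choice of parameter regime is thus theirs, and Theorem~\ref{ThmMain} proves their prediction at the non-linear level. For numerical results with rotation see \cite{DERS,SGC}.

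On the rigorous side, Hintz and Vasy \cite{HV17} showed that linear waves which decay at rate $\alpha$ have Sobolev regularity almost $\frac12+\alpha/\kappa_C$ at the Cauchy horizon. Hintz \cite{H25} located the quasinormal modes of size $O(\kappa_C)$ of the Klein--Gordon equation near extremality. For non-linear equations, extensions were constructed in spherical symmetry, assuming a decay rate along the event horizon, by Costa, Gir\~ao, Nat\'ario and Silva \cite{CGNS} and by Rossetti \cite{Ros}. We are not aware of an earlier proof that $C^2$, or even $H^1$, extendibility holds on an open set of data. For $\Lambda=0$ the picture is different: Dafermos and Luk \cite{DL} proved continuous extendibility near Kerr, while higher regularity generically fails; see Luk and Oh \cite{LO} in spherical symmetry and the recent preprint \cite{OAI}.

The analysis outside the black hole rests on Vasy's Fredholm theory \cite{V13} and on the estimates at normally hyperbolic trapping of Wunsch and Zworski \cite{WZ} and Dyatlov \cite{Dy}, in the form given in \cite{HV16}. For recent progress on rapidly rotating black holes, which we do not need, see \cite{PV,HPV,H26}.

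In \S\ref{SecOverview} we explain the proof, state the general extension theorem on which it relies, and describe the rest of the paper.

\section{Overview of the proof and a general extension result}\label{SecOverview}

We take from the literature the microlocal estimates collected in Proposition~\ref{PropStrip}, and the following stability theorem.

\begin{thm}[Hintz \cite{H18}]\label{ThmHintz}
Let $b_0$ be subextremal RNdS parameters and $\eta>0$ small. There are an integer $s$ and $\alpha>0$ with the following property. Smooth initial data on $\Sigma_0$ which are close enough in $H^s$ to those of $b_0$ are attained by a smooth solution $(g,F)$ of \eqref{EqEM} on $\Omega_\eta$ with
\[
 g-g_b=O(e^{-\alpha t_*}),\qquad F-F_b=O(e^{-\alpha t_*}).
\]
Here $b\to b_0$, and $g\to g_{b_0}$ uniformly, as the data tend to those of $b_0$.
\end{thm}

In particular $t_*$ is a time function for $g$, and future causal curves can only leave through the lateral boundaries of $\Omega_\eta$. So $\Omega_\eta$ lies in the maximal development of any data set containing $\Sigma_0$. There are then three steps.

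\begin{enumerate}
\item \emph{The spectral gap of RNdS.} Normalize $r_e=1$. As $\eps\to0$, the $(t,r)$-geometry varies on a length scale $\eps^{-1/2}$, while the spheres keep radius close to $1$. Every radiative spherical harmonic therefore behaves like a very heavy field in two dimensions, so the problem is semiclassical \emph{for all angular momenta at once}. The width of the resonance-free strip is then set by the instability of the photon sphere, which is of order $\eps^2$ uniformly in $\delta$. On the other hand, $\kappa_C$ is of order $\delta\eps^2$.

\item \emph{Rotation, gauge and non-linear terms.} An open set of data necessarily produces rotating black holes, so the gap has to be moved from $b_0$ to $b$. A gauge-fixed operator may have many unphysical resonances in the strip. The absence of physical ones is, however, the exactness of a complex of finite-dimensional spaces, and this is an open condition. We then raise the decay rate from $\alpha$ to $\gamma$ by finitely many changes of coordinates.

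\item \emph{The interior.} After magnification, a thin neighborhood of the Cauchy horizon is close to a flat model which does not depend on the black hole. Energy estimates of order $m$ therefore lose at most $C_m\kappa_C$ in the exponential rate, with $C_m$ universal. Faster decay allows us to solve the gauge-fixed equations across the horizon. The constraints beyond it are then restored by a correction supported on one side.
\end{enumerate}

The third step applies to every subextremal RNdS black hole:

\begin{thmi}\label{ThmExt}
For each $k\geq2$ there is $\beta_k>0$, depending only on $k$, such that the following holds. Let $b_0$ be subextremal RNdS parameters, and let $b$ be sufficiently close to $b_0$. If a solution as in Theorem~\ref{ThmHintz} decays to $b$ at a rate $\gamma>\beta_k\kappa_C$, then the maximal globally hyperbolic development of any smooth data set containing its data has a $C^k$ extension.
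\end{thmi}

In \S\ref{SecStrip} we recall the theory of resonances in a strip and verify its hypotheses for the gauge-fixed Einstein--Maxwell operator. The spectral gap is proved in \S\ref{SecGap}, and Theorem~\ref{ThmDecay} in \S\ref{SecDecay}. Finally, \S\ref{SecInterior} treats the interior and ends with the proofs of Theorems~\ref{ThmExt} and \ref{ThmMain}.

\section{Resonances in a strip}\label{SecStrip}

\subsection{Estimates at normally hyperbolic trapping}

Let $f$ and $R>0$ be smooth on $[r_e-\eta,r_c+\eta]$. Suppose that $f$ vanishes only at $r_e$ and $r_c$, does so simply, and is positive in between. Suppose also that $f/R^2$ has a single critical point $r_P$ in $(r_e,r_c)$, which is non-degenerate. We call the metric
\[
 -f\,dt^2+f^{-1}dr^2+R^2\mathring g,
\]
extended to $\R_{t_*}\times\cX_\eta$ as above, a \emph{static model}. The radial motion of its null geodesics takes place in the potential $f/R^2$. The geodesic flow thus has the same structure as for Schwarzschild--de Sitter: there are radial sets at the two horizons, and a normally hyperbolic trapped set $\Gamma$ over $r=r_P$. The expansion rate at $\Gamma$, measured by $t_*$, is
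\begin{equation}\label{EqNu}
 \nu=\Bigl(-\tfrac12 fR^2\,(f/R^2)''\Bigr)^{1/2}\Big|_{r=r_P}.
\end{equation}
Subextremal RNdS metrics are static models, since $(f/r^2)'=-2r^{-5}(r^2-3Mr+2Q^2)$ has one root in $(r_C,r_e)$ and one in $(r_e,r_c)$.

Consider $t_*$-independent second order operators $P_\fp$ on a vector bundle, whose coefficients depend continuously in $C^\infty$ on a parameter $\fp$ in a compact metric space with base point $0$. We assume that the principal symbol of $P_\fp$ is $g_\fp^{-1}$ times the identity, that $g_0$ is a static model, and that each $g_\fp$ is a static model or a KNdS metric. There is a unique connection $D$ such that $P_0+\tr_{g_0}D^2$ has order zero. We require:
\begin{itemize}
\item[(T)] For some $C$ and $N$, the $D$-parallel transport along the geodesics in $\Gamma$ from $t_*=t$ to $t_*=t'$ has norm at most $C(1+|t-t'|)^N$, in a $t_*$-independent positive definite fiber metric.
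\end{itemize}

A \emph{generalized mode} of frequency $\sigma$ is a section $e^{-i\sigma t_*}\sum_{j\leq J}t_*^ju_j$ with $u_j$ smooth on $\cX_\eta$; it is a \emph{mode} if $J=0$. We call $\sigma$ a \emph{resonance} of $P$ if $\ker P$ contains a non-zero mode of frequency $\sigma$. The span of the generalized modes in $\ker P$ with frequencies in a set $S$ is denoted $\cR(P,S)$. Finally, $\hat P(\sigma)=e^{i\sigma t_*}Pe^{-i\sigma t_*}$ acts on sections over $\cX_\eta$, and $H^s$ is the Sobolev space of extendible distributions on $\cX_\eta$.

\begin{prop}\label{PropStrip}
Assume \textup{(T)} and let $0<\gamma<\nu/2$. There are $s_0,\sigma_0,C$ such that the following holds for $\fp$ near $0$ and $-\gamma\leq\Im\sigma\leq0$.
\begin{enumerate}
\item For $s\geq s_0$, the inverse $\hat P_\fp(\sigma)^{-1}\colon H^{s-1}\to H^s$ is meromorphic. Its poles have finite rank and are the resonances. For $|\Re\sigma|\leq\sigma_0$,
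\begin{equation}\label{EqFred}
 \|u\|_{H^{s_0}}\leq C\bigl(\|\hat P_\fp(\sigma)u\|_{H^{s_0-1}}+\|u\|_{H^{s_0-1}}\bigr).
\end{equation}
\item There are no resonances with $|\Re\sigma|\geq\sigma_0$. In this region, for each $\fp$ and $s\geq s_0$, the norm of the inverse is polynomially bounded in $\sigma$.
\item Let $S=\{-\gamma_2<\Im\sigma<-\gamma_1\}$, where $0\leq\gamma_1<\gamma_2\leq\gamma$, and suppose $P_0$ has no resonances on $\pa S$. Then for $\fp$ in a possibly smaller neighborhood of $0$, the finite-dimensional space $\cR(P_\fp,S)$ has a basis depending continuously in $C^\infty$ on $\fp$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1), including the uniformity in $\fp$, is the Fredholm theory of \cite[\S2]{V13}; see \cite[\S5.1]{HV18} for bundles and spacelike boundaries. Given (1) and (2), part (3) is the perturbation theory of resonant states in \cite[\S5.1]{HV18}.

Part (2) is Dyatlov's estimate \cite{Dy} in the form of \cite[Theorems~4.7 and 5.5]{HV16}, which is applied to bundles in \cite{HV16,H17,HV18}. It is uniform in $\fp$ by \cite[\S4.4]{HV16}, since the trapped sets, their stable and unstable manifolds and the expansion rates depend continuously on $\fp$; for KNdS this follows from the separability of the geodesic equation, see also \cite{H18}. The hypothesis of these theorems is that the skew-adjoint part of the operator be smaller at $\Gamma$ than half the expansion rate. One may first conjugate by an elliptic pseudodifferential operator of order $0$, which amounts to using a fiber metric that depends on the point of phase space \cite[\S3]{H17}. When the flow is parametrized by $t_*$, the skew-adjoint part is bounded by $|\Im\sigma|$ plus the logarithmic rate at which the length of $D$-parallel vectors changes in this metric.

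It therefore suffices to make this rate arbitrarily small for $\fp=0$; the resulting strict inequality persists for nearby $\fp$. Let $\Pi_t$ be parallel transport along $\Gamma$ for time $t$, let $\chi\geq0$ be a cutoff equal to $1$ near $0$, and put
\[
 |v|_c^2=\int\chi(t/T)e^{-c\langle t\rangle}|\Pi_tv|^2\,dt,\qquad c>0.
\]
Differentiating along the flow puts a derivative on the weight. By (T), the term involving $\chi'$ is $o(1)|v|^2$ as $T\to\infty$. Hence $\bigl|\frac{d}{dt}|\Pi_tv|_c^2\bigr|\leq2c|\Pi_tv|_c^2$ for large $T$, and we take $c$ small.
\end{proof}

\begin{cor}\label{CorExp}
Let $P=P_\fp$ with $\fp$ near $0$. Let $0<\alpha'\leq\gamma$, suppose that there is no resonance on $\Im\sigma=-\alpha'$, and let $\phi=O(e^{-\alpha''t_*})$ with $\alpha''>\alpha'$.
\begin{enumerate}
\item There is $u=O(e^{-\alpha't_*})$ with $Pu=\phi$ for large $t_*$.
\item If $Pu=\phi$ and $u=O(e^{-\alpha t_*})$ with $0<\alpha<\alpha'$, then $u=u_0+O(e^{-\alpha't_*})$ for some $u_0\in\cR(P,\{-\alpha'<\Im\sigma\leq-\alpha\})$.
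\end{enumerate}
\end{cor}

\begin{proof}
For (1), cut $\phi$ off to large $t_*$, apply $\hat P(\sigma)^{-1}$ to its Fourier transform in $t_*$, and invert the transform along $\Im\sigma=-\alpha'$. For (2), cut off $u$ instead. Its transform is holomorphic in $\Im\sigma>-\alpha$ and continues meromorphically by the equation. Shift the contour to $\Im\sigma=-\alpha'$; the residues give $u_0$.
\end{proof}

\subsection{The gauge-fixed Einstein--Maxwell operator}

We write perturbations of $(g_b,F_b)$ as $(g_b+u,F_b+d\fa)$ and put $U=(u,\fa)$. Let $\sE=\sE_b$ be the linearization of
\[
 U\mapsto\bigl(2(\Ric(g)-\Lambda g-2T),\,-\nabla^iF_{ij}\bigr).
\]
With $\bar u=u-\frac12(\tr u)g_b$, define indefinite fiber products on perturbations and on gauge parameters $\Xi=(X,\chi)$, consisting of a vector field and a function, by
\[
 \langle U,U\rangle=\tfrac12\bar u^{ij}u_{ij}+4\fa^i\fa_i,\qquad
 \langle\Xi,\Xi\rangle=X^iX_i+4\chi^2 .
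\]
Their signatures are $(9,5)$ and $(4,1)$. The operator $-\sE$ is the Hessian of the action $\int(\operatorname{Scal}-2\Lambda-F_{ij}F^{ij})$ at a critical point, so it is formally self-adjoint. The operator generating gauge transformations, and its adjoint, are
\[
 \sG\Xi=(\mathcal L_Xg_b,\ \iota_XF_b+d\chi),\qquad
 \sG^*U=(-\nabla^i\bar u_{ij}+4(F_b)_{ji}\fa^i,\ -\nabla^i\fa_i).
\]
We have $\sE\sG=0$. The operators
\[
 \sP=\sE+\sG\sG^*,\qquad \sW=\sG^*\sG
\]
are formally self-adjoint, have principal part $-\nabla^i\nabla_i$, and satisfy $\sP\sG=\sG\sW$.

\begin{lemma}\label{LemT}
For subextremal RNdS parameters $b_0$, both $\sW_{b_0}$ and $\sP_{b_0}$ satisfy \textup{(T)}.
\end{lemma}

\begin{proof}
By self-adjointness, the associated connections preserve the fiber products. Suppose that parallel transport along $\Gamma$ preserves a totally null subbundle $\mathcal V$, that it is polynomially bounded on $\mathcal V$, and that $\mathcal V^\perp/\mathcal V$ is positive definite. Then it is isometric on $\mathcal V^\perp/\mathcal V$, and polynomially bounded on the quotient by $\mathcal V^\perp$, which is dual to $\mathcal V$. The transport equation is block triangular, with bounded coefficients since $\Gamma$ is compact modulo scaling and time translations. Duhamel's formula gives (T).

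Let $\xi$ be the affinely parametrized tangent of a geodesic in $\Gamma$. Its size is constant, since $r=r_P$ and the energy is conserved. Up to terms of order zero,
\[
 \sW(X,\chi)=\bigl(-\Box X_j+4F_{ji}\nabla^i\chi,\ -\Box\chi-F_{ji}\nabla^iX^j\bigr),
\]
so the transport equations are $\nabla_\xi X_j=2F_{ji}\xi^i\chi$ and $\nabla_\xi\chi=-\frac12F_{ji}X^j\xi^i$. They are solved by $(\xi,0)$. Its span is a subbundle $\mathcal V$ as required, in view of the signature $(4,1)$.

For $\sP$, let $\mathcal V=\{(\xi\otimes X+X\otimes\xi,\chi\xi)\}$ be the range of the principal symbol of $\sG$ at $\xi$. This symbol is injective, and its range is totally null because $\sG^*\sG$ is characteristic at $\xi$. Thus $\mathcal V$ has rank $5$ and $\mathcal V^\perp/\mathcal V$ is positive definite. Since $\sP\sG=\sG\sW$, the operator $\sG$ maps geometric optics solutions for $\sW$ to ones for $\sP$. Its symbol therefore intertwines the two parallel transports, and the bound on $\mathcal V$ follows from (T) for $\sW$.
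\end{proof}

\section{The spectral gap}\label{SecGap}

By scaling we may take $r_e=1$, letting $\Lambda$ vary. Then
\[
 r^2f=\tfrac\Lambda3(r-r_C)(r-1)(r_c-r)(r+r_C+1+r_c),\qquad r_C=1-\delta\eps,\quad r_c=1+\eps.
\]
Comparing coefficients determines the parameters, and gives $(\Lambda,M,Q^2)=(\frac12,\frac23,\frac12)+O(\eps)$. With $r=1+\eps x$,
\begin{equation}\label{EqPhi}
 f=\eps^3\varphi_\eps(x),\qquad \varphi_\eps=(1+O(\eps))\varphi_0,\qquad \varphi_0=\tfrac23x(x+\delta)(1-x),
\end{equation}
in $C^\infty$ on bounded sets. Hence $\kappa_C=\frac13\delta(1+\delta)\eps^2(1+O(\eps))$.

Let $\nu_0$ be the rate \eqref{EqNu} of the static model with $f=\varphi_0$ and $R=1$. As $\delta\to0$, the maximum of $\varphi_0$ tends to $x=\frac23$, and $\nu_0^2\to\frac12\cdot\frac{8}{81}\cdot\frac43=\frac{16}{243}>\frac1{16}$. \emph{We fix $\delta$ so small that $\nu_0>\frac14$.} The rate of $g_{b_0}$ itself is $\nu=\eps^2(\nu_0+o(1))$, so for small $\eps$
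\begin{equation}\label{EqNuBig}
 \eps^2/9<\nu/2 .
\end{equation}

\begin{thm}\label{ThmGap}
Let $\eps$ be sufficiently small, and $0<\eta\leq\delta\eps/2$. Let $U$ be a generalized mode of frequency $\sigma$, where $-\eps^2/9\leq\Im\sigma<0$, which involves finitely many spherical harmonics. If $\sE_{b_0}U=0$ on $\Omega_\eta$, then $U=\sG_{b_0}\Xi$ for a generalized mode $\Xi$ of frequency $\sigma$.
\end{thm}

\subsection{Master equations}

The reduction to scalar equations goes back to Regge, Wheeler, Zerilli and Moncrief \cite{Mon}; for $\Lambda\neq0$ see \cite{MM,KI,H18}. We need it across the horizons and for $\Im\sigma<0$, so we derive it in a covariant form, following \cite{GS,COS}.

In this subsection the indices $a,b,c$, and $\nabla$ and $\Box$, refer to the metric $\hat g=-f\,dt^2+f^{-1}dr^2$ on the $(t_*,r)$-domain. We write $r_a=\nabla_ar$, so $r^ar_a=f$ and $\nabla_ar_b=\frac12f'\hat g_{ab}$. The area form $\omega$ satisfies $\omega_{ac}\omega_b{}^c=-\hat g_{ab}$, and $F_{b_0}=Qr^{-2}\omega$. For a spherical harmonic $Y$ of degree $\ell\geq1$, put
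\[
 L=\ell(\ell+1),\qquad \mu=L-2,\qquad \mathcal H=L+rf'-2f=\mu+\frac{6M}r-\frac{4Q^2}{r^2}.
\]
By \eqref{EqPhi}, $\mathcal H=L+O(\eps)\neq0$. Let $p$ be a root of
\begin{equation}\label{EqRoot}
 \mu p^2-6Mp-4Q^2=0.
\end{equation}
There are two distinct roots for $\ell\geq2$ and one for $\ell=1$. For small $\eps$ they all lie in $[-\frac35,\frac32]\setminus\{0\}$. The \emph{master equations} are
\begin{align}
 \Box N&=\frac1{r^2}\Bigl(L-\frac{\mu p}r+\frac{4Q^2}{r^2}\Bigr)N,\label{EqAx}\\
 \Box N&=\frac{LN-2p\,r^a\nabla_aN}{r(r+p)}.\label{EqPol}
\end{align}

\begin{lemma}\label{LemMaster}
Let $\sigma\neq0$, and suppose that no master equation has a non-zero mode solution of frequency $\sigma$. Then every generalized mode $U\in\ker\sE_{b_0}$ of frequency $\sigma$, involving finitely many spherical harmonics, is of the form $\sG_{b_0}\Xi$ with $\Xi$ smooth on $\Omega_\eta$.
\end{lemma}

\begin{proof}
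Applying powers of $\pa_{t_*}+i\sigma$ shows that the master equations have no generalized mode solutions of frequency $\sigma$ either. We may treat each harmonic and each parity separately.

\emph{Axial perturbations.} Let $\mathbb V=\mathring*\,dY$. A gauge transformation determined algebraically by $U$ brings it to the form $u=2r^2w_a\mathbb V_A\,dx^ad\theta^A$, $\fa=\beta\mathbb V$. Write $dw=\varpi\omega$ and $\Theta=r^4\varpi+4Q\beta$. The mixed components of Einstein's equation and the angular components of Maxwell's equation read
\[
 \omega_{ab}\nabla^b\Theta+\mu r^2w_a=0,\qquad \Box\beta=Lr^{-2}\beta-Q\varpi.
\]
The first equation gives $\mu\varpi=\nabla^a(r^{-2}\nabla_a\Theta)$. Substituting $\varpi=r^{-4}(\Theta-4Q\beta)$, we obtain
\[
 r^2\Box\frac\Theta r=\Bigl(L-\frac{6M}r+\frac{4Q^2}{r^2}\Bigr)\frac\Theta r-\frac{4Q\mu}r\beta,\qquad
 r^2\Box\beta=\Bigl(L+\frac{4Q^2}{r^2}\Bigr)\beta-\frac Qr\,\frac\Theta r .
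\]
By \eqref{EqRoot}, $N=p\Theta/r+4Q\beta$ solves \eqref{EqAx}, and so it vanishes. If $\ell\geq2$, the two roots give $\Theta=\beta=0$, and then $w=0$. If $\ell=1$, then $\Theta$ is constant, hence zero since $\sigma\neq0$. Thus $\beta=0$ and $dw=0$. Then $w=d\psi$, and $U$ is generated by the vector field $\psi\mathbb V^A\pa_A$.

\emph{Polar perturbations with $\ell\geq2$.} A gauge transformation determined by $U$ through $t_*$-independent differential operators gives
\begin{equation}\label{EqRW}
 u=\bigl(H_{ab}\,dx^adx^b+r^2K\mathring g\bigr)Y,\qquad \fa=\alpha_aY\,dx^a.
\end{equation}
The trace-free angular part of Einstein's equation says that $H^a_a=0$. We compute to first order with the metric $\hat g+HY$ and the radius $R=r(1+\frac12KY)$. Write $F_{ab}=\mathcal QR^{-2}\omega_{ab}$, and define $A$ by $\mathcal Q=Q+LAY$. Maxwell's equations and the mixed components of Einstein's equation are
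\begin{equation}\label{EqMaxw}
 \alpha^b=\omega^{ab}\nabla_aA,\qquad \Box A=\frac{LA-QK}{r^2},\qquad \nabla^bH_{ab}-\nabla_aK=-\frac{4Q}{r^2}\nabla_aA.
\end{equation}
In the next two displays, $\hat g$ and $\nabla$ stand for the perturbed metric and its connection. The $ab$ components of Einstein's equation are
\begin{equation}\label{EqEab}
\begin{split}
 -\frac2R\nabla_a\nabla_bR+\Bigl(\frac{2\Box R}R+\frac{|dR|^2-1}{R^2}&+\Lambda+\frac{\mathcal Q^2}{R^4}\Bigr)\hat g_{ab}\\
 &+\frac L{2r^2}(H_{ab}-K\hat g_{ab})Y=0.
\end{split}
\end{equation}
Define the variation $\mathfrak m$ of the mass function by
\[
 \frac R2(1-|dR|^2)-\frac{\Lambda R^3}6+\frac{\mathcal Q^2}{2R}=M+\mathfrak mY.
\]
Explicitly,
\begin{equation}\label{EqMass}
 \mathfrak m=\frac r2\Bigl((\tfrac12rf'-f)K-r\,r^a\nabla_aK+H_{ab}r^ar^b\Bigr)+\frac{QLA}r .
\end{equation}
Subtract from \eqref{EqEab} its trace times $\hat g_{ab}$, and contract with $\frac12R^2\nabla^bR$. This gives $\nabla_a\mathfrak m=QLr^{-1}\nabla_aA-\frac L4(H_{ab}r^b+Kr_a)$. So $\zeta=-4\mathfrak m/L-rK$ satisfies
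\begin{equation}\label{EqZeta}
 \nabla_a\zeta=H_{ab}r^b-r\nabla_aK-\frac{4Q}r\nabla_aA.
\end{equation}
Inserting this into \eqref{EqMass} yields
\begin{equation}\label{EqK}
 \mathcal HK=-\frac Lr\zeta-2r^a\nabla_a\zeta-\frac{8Q}rr^a\nabla_aA-\frac{4QL}{r^2}A.
\end{equation}
By \eqref{EqMaxw} and \eqref{EqZeta}, the trace of \eqref{EqEab} is $r^2\Box K=\mu K+2r^a\nabla_a\zeta-4Q\Box A$. The divergence of \eqref{EqZeta} therefore reduces to
\begin{equation}\label{EqBoxZeta}
 r\Box\zeta=-\mu K-2r^a\nabla_a\zeta.
\end{equation}
Put $N=p\zeta-4QA$. Then
\[
 \Box N=-\Bigl(\frac{\mu p}r-\frac{4Q^2}{r^2}\Bigr)K-\frac{2p}rr^a\nabla_a\zeta-\frac{4QL}{r^2}A.
\]
By \eqref{EqRoot}, the bracket equals $p\mathcal H/(r+p)$. Substituting \eqref{EqK} shows that $N$ solves \eqref{EqPol}. Thus $N=0$ for both roots, so $\zeta=A=0$. Now \eqref{EqMaxw}, \eqref{EqK} and \eqref{EqZeta} give $\alpha=0$, $K=0$ and $H_{ab}r^b=0$. As $H$ is trace-free, it vanishes where $f\neq0$, hence everywhere.

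\emph{Polar perturbations with $\ell=1$.} The form \eqref{EqRW} can again be arranged. It is now preserved by the vector fields $-r^2\nabla^a\psi\,Y\pa_a+\psi\mathring\nabla^AY\pa_A$, for arbitrary $\psi(t_*,r)$. These generate
\[
 H_{ab}=-2\nabla_{(a}(r^2\nabla_{b)}\psi),\qquad K=-2r\,r^a\nabla_a\psi-2\psi,\qquad A=-Q\psi.
\]
Solving a wave equation for $\psi$ forward from $t_*=0$, we arrange $H^a_a=0$. The preceding computation then applies, and $N$ solves \eqref{EqPol}. The remaining gauge freedom consists of those $\psi$ with $\nabla^a(r^2\nabla_a\psi)=0$. For the perturbation generated by such a $\psi$, \eqref{EqZeta} and \eqref{EqK} give $\zeta=6M\psi$, so $N=(6Mp+4Q^2)\psi=0$.

Our gauge-transformed perturbation need not be a generalized mode. However, a power of $\pa_{t_*}+i\sigma$ maps it to a residual gauge perturbation. So $N$ is a generalized mode, and $N=0$. By \eqref{EqBoxZeta}, $A=p\zeta/(4Q)$ then satisfies $\nabla^a(r^2\nabla_aA)=0$. We can thus use the residual freedom to arrange $A=\zeta=0$, and conclude as before.

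\emph{The case $\ell=0$.} Maxwell's equation and \eqref{EqEab}, with $L=0$, show that the variations of $\mathcal Q$ and of the mass function are constant. They vanish because $\sigma\neq0$. By the linearized Birkhoff theorem, $U$ is locally pure gauge. The local gauge parameters differ by globally defined ones, and the $(t_*,r)$-domain is simply connected, so they can be patched together.
\end{proof}

\subsection{The semiclassical limit}

\begin{lemma}\label{LemSemi}
For small $\eps$, no master equation has a non-zero mode solution with $-\eps^2/9\leq\Im\sigma\leq0$.
\end{lemma}

\begin{proof}
Each master equation has the form $\Box N+B(r)r^a\nabla_aN=V(r)N$. The functions $B$ and $V/L$ are bounded in $C^\infty$ near $r=1$, uniformly in $\eps$, $\ell$ and $p$. Moreover, $V\geq cL$ for $r=1+O(\eps)$, with a uniform $c>0$. This is clear for \eqref{EqPol}, and for \eqref{EqAx} when $\ell=1$. For \eqref{EqAx} with $\ell\geq2$,
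\[
 \mu p=3M\pm\sqrt{9M^2+4Q^2\mu}=2\pm\sqrt{2L}+O(\eps\sqrt L),
\]
so that $V=L\mp\sqrt{2L}+O(\eps L)$, and here $L\geq6$.

Suppose that there are non-zero modes $N_j$, with frequencies $\sigma_j$ in the stated strips, for a sequence $\eps_j\to0$ and arbitrary degrees $\ell_j$. They solve ordinary differential equations in $x$, and so extend to $x\in[-\delta/2,1+\delta/2]$. With $\tilde t=\eps^2t$ we have $\hat g=\eps^{-1}\hat g_\eps$, where $\hat g_\eps=-\varphi_\eps d\tilde t^2+\varphi_\eps^{-1}dx^2$. Being a mode does not depend on the choice of the regular time function $\tilde t_*$, which we take to depend continuously on $\eps\geq0$.

Since $V_j(1)/\eps_j\to\infty$, there are integers $n_j\to\infty$ such that
\[
 v_j(x):=\frac{V_j(1+\eps_jx)}{\eps_j\,n_j(n_j+1)}\to1\quad\text{in }C^\infty.
\]
If $Y_j$ is a spherical harmonic of degree $n_j$, then $N_jY_j$ is a mode solution of frequency $\tilde\sigma_j=\sigma_j/\eps_j^2$ for
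\[
 P_j=-\Box_{\hat g_{\eps_j}}-\eps_jB_j\,\hat g_{\eps_j}^{-1}(dx,d\,\cdot\,)-v_j\Delta_{\Sph^2}.
\]
For large $j$, the principal symbol of $P_j$ is that of a static model. The $P_j$ converge to minus the scalar wave operator of $\hat g_0+\mathring g$, which trivially satisfies (T) and has expansion rate $\nu_0>\frac14$. So Proposition~\ref{PropStrip} applies to this family with $\gamma=\frac19$.

By part (2), $|\Re\tilde\sigma_j|\leq\sigma_0$ for large $j$. By \eqref{EqFred}, the spatial part $u_j$ of $N_jY_j$ then satisfies $\|u_j\|_{H^{s_0}}\leq C\|u_j\|_{H^{s_0-1}}$. Normalized in $H^{s_0-1}$, the $u_j$ thus have a convergent subsequence with non-zero limit. Since $n_j\to\infty$, this limit is orthogonal to every spherical harmonic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmGap}]
The two lemmas give $U=\sG\Xi_0$ with $\Xi_0$ smooth. Choose $J$ with $(\pa_{t_*}+i\sigma)^JU=0$. Then $\Xi_1=(\pa_{t_*}+i\sigma)^J\Xi_0$ lies in $\ker\sG$. The Killing fields of $g_{b_0}$ are spanned by $\pa_{t_*}$ and the rotations, and the corresponding functions $\chi$ depend only on $r$. So $\Xi_1$ is independent of $t_*$, and $\Xi=\Xi_0-(i\sigma)^{-J}\Xi_1$ is the required generalized mode.
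\end{proof}

\section{The decay rate of non-linear perturbations}\label{SecDecay}

We fix $\delta$ and $\eps$ as in \S\ref{SecGap} and put $\gamma=\eps^2/10$. Let $\alpha$ be as in Theorem~\ref{ThmHintz}; we may assume $\alpha<\gamma$.

\subsection{Linear decay modulo gauge}

Fix $\eta'\in(0,\eta]$ and work on $\Omega_{\eta'}$. By Lemma~\ref{LemT} and \eqref{EqNuBig}, Proposition~\ref{PropStrip} applies to the families $\sP_b$ and $\sW_b$ in the strip of width $\eps^2/9$. Choose $\gamma_1\in(0,\alpha/2)$ and $\gamma_2\in(\gamma,\eps^2/9)$ so that neither $\sP_{b_0}$ nor $\sW_{b_0}$ has a resonance on the boundary of
\[
 S=\{-\gamma_2<\Im\sigma<-\gamma_1\}.
\]

\begin{lemma}\label{LemExact}
For $b$ near $b_0$, we have $\cR(\sP_b,S)\cap\ker\sG_b^*=\sG_b\cR(\sW_b,S)$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ follows from $\sP\sG=\sG\sW$ and $\sG^*\sG=\sW$.

Let $b=b_0$. The left hand side is finite-dimensional and invariant under rotations and time translations. It is thus spanned by generalized modes $U$ with finitely many spherical harmonics, and these satisfy $\sE U=0$. By Theorem~\ref{ThmGap}, $U=\sG\Xi$ for a generalized mode $\Xi$, and $\sW\Xi=\sG^*U=0$. This proves equality at $b_0$.

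Both resonant spaces have bases which are continuous in $b$, and the rank of a linear map is lower semicontinuous. So when $b$ moves slightly away from $b_0$, the dimension of the left hand side cannot increase, and that of the right hand side cannot decrease.
\end{proof}

\begin{prop}\label{PropLin}
Let $b$ be near $b_0$. Let $a\in[\alpha,\gamma]$ and $a^+=\min(\frac32a,\gamma)$. If $U=O(e^{-at_*})$ and $\sE_bU=O(e^{-2at_*})$, then there is $\Xi=O(e^{-3at_*/4})$ such that $U-\sG_b\Xi=O(e^{-a^+t_*})$.
\end{prop}

\begin{proof}
Choose $a_1\in(\frac34a,a)$ and $a_2\in(a^+,\min(2a,\gamma_2))$ so that the lines $\Im\sigma=-a_1,-a_2$ contain no resonances of $\sP_b$ or $\sW_b$. By Corollary~\ref{CorExp}(1), there is $\Xi_1=O(e^{-a_1t_*})$ with $\sW\Xi_1=\sG^*U$ for large $t_*$. Then $U_1=U-\sG\Xi_1$ satisfies
\[
 U_1=O(e^{-a_1t_*}),\qquad \sG^*U_1=0,\qquad \sP U_1=\sE U=O(e^{-2at_*}).
\]
By Corollary~\ref{CorExp}(2), $U_1=U_0+O(e^{-a_2t_*})$, where $U_0\in\cR(\sP,S)$ has frequencies in $-a_2<\Im\sigma\leq-a_1$. Now $\sG^*U_0$ is a sum of generalized modes with such frequencies and is also $O(e^{-a_2t_*})$, so it vanishes. Lemma~\ref{LemExact} gives $U_0=\sG\Xi_2$. Since $\sG$ commutes with $\pa_{t_*}$, we can take $\Xi_2$ to involve only the frequencies of $U_0$. Put $\Xi=\Xi_1+\Xi_2$.
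\end{proof}

\subsection{Proof of Theorem~\ref{ThmDecay}}

Choose $n$ with $(\frac32)^n\alpha\geq\gamma$, and numbers $\eta=\eta_0>\dots>\eta_n=\eta/2$. These do not depend on the data. Hence, for data close enough to those of $b_0$, Proposition~\ref{PropLin} holds on each $\Omega_{\eta_j}$ for the parameter $b$ given by Theorem~\ref{ThmHintz}.

Suppose that $g-g_b$ and $F-F_b$ are $O(e^{-at_*})$ on $\Omega_{\eta_j}$, with $a\in[\alpha,\gamma]$. Since $F-F_b$ is closed,
\begin{equation}\label{EqPot}
 F-F_b=d\fa,\qquad \fa=-\int_{t_*}^\infty\iota_{\pa_{t_*}}(F-F_b)\,dt_*=O(e^{-at_*}).
\end{equation}
Put $U=(g-g_b,\fa)$. The equations \eqref{EqEM} give $\sE_bU=O(e^{-2at_*})$. Let $\Xi=(X,\chi)$ be as in Proposition~\ref{PropLin}; taking real parts, we may assume it is real. For large $T$, the time one flow $\Phi$ of $-X$ embeds $[T,\infty)\times\cX_{\eta_{j+1}}$ into $\Omega_{\eta_j}$. Taylor's formula gives
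\begin{align*}
 \Phi^*g-g_b&=(g-g_b)-\mathcal L_Xg_b+O(e^{-3at_*/2})=O(e^{-a^+t_*}),\\
 \Phi^*F-F_b&=d(\fa-\iota_XF_b-d\chi)+O(e^{-3at_*/2})=O(e^{-a^+t_*}).
\end{align*}
The pair $(\Phi^*g,\Phi^*F)$ again solves \eqref{EqEM} for large $t_*$. Starting from $a=\alpha$, we reach the rate $\gamma$ after $n$ steps. The formula for $\gamma/\kappa_C$ follows from \eqref{EqPhi}. \qed

\section{Extension across the Cauchy horizon}\label{SecInterior}

We work under the assumptions of Theorem~\ref{ThmExt}, and write $\kappa=\kappa_C$ and $\beta=\gamma/\kappa$. Let $\cM$ be the maximal development. We use the coordinates in which the solution decays at rate $\gamma$. By \eqref{EqPot}, it has the form $(g_b+u,F_b+d\fa)$ with $U=(u,\fa)=O(e^{-\gamma t_*})$.

Let $r_1=r_e-\eta/4$. For large $T$, the hypersurface $\Sigma_1=\{r=r_1,\ t_*>T\}$ is spacelike. It is also acausal in $\cM$. Indeed, a causal curve between two of its points stays in the late part of $\Omega_\eta$, which is separated by $\{r=r_1\}$, and it can cross this hypersurface in only one direction.

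\subsection{Rescaling and gauge}

For $r_C<r<r_e$, let $w=r_*-t$, where $dr_*=dr/f$. Then
\[
 g_{b_0}=-f\,dw^2+2\,dw\,dr+r^2\mathring g,
\]
which is smooth across $r=r_C$. The vector field $-\pa_r$ is future directed, and $w=-t_*+\mathrm{const}$ on $\Sigma_1$. In the corresponding Kerr coordinates, $(g_b,F_b)$ is smooth and independent of $w$ for $r_C/2\leq r\leq r_1$, and tends to $(g_{b_0},F_{b_0})$ in $C^\infty$ as $b\to b_0$.

For small $\lambda>0$, put $s=\kappa w$ and $r=r_C+\lambda\kappa x$. We replace $(g,F,\Lambda)$ by $(\lambda^{-1}g,\lambda^{-1/2}F,\lambda\Lambda)$, which preserves \eqref{EqEM}. Let
\[
 e=ds^2+dx^2+\lambda^{-1}r_C^2\mathring g,\qquad
 \bar g=2x\,ds^2+2\,ds\,dx+\lambda^{-1}r_C^2\mathring g.
\]
From now on we measure tensors with the Riemannian metric $e$ and its connection $\nabla$. Note that $-f/(\lambda\kappa^2)=2x+O(\lambda)$. On $-3\leq x\leq2$, the rescaled quantities $g_{b_0}-\bar g$, $F_{b_0}$ and $\Lambda$, as well as the curvature of $e$, therefore tend to zero with all derivatives as $\lambda\to0$.

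Let $m=k+6$. We fix $\lambda$ so small, and then take $b$ so close to $b_0$, that
\begin{equation}\label{EqUniv}
 \|g_b-\bar g\|_{C^{m+3}}+\|F_b\|_{C^{m+3}}+\Lambda+\|\mathrm{Riem}(e)\|_{C^{m+3}}\leq c_0\quad\text{on }-3\leq x\leq2,
\end{equation}
where $c_0>0$ is a small absolute constant. Let $x_1>2$ correspond to $r_1$, and put $\tau=s-x/4$. For a dual metric of the form $2\pa_s\pa_x-2\rho(x)\pa_x^2+(\text{angular part})$,
\begin{equation}\label{EqCausal}
 |d\tau|^2=-\tfrac12\bigl(1+\tfrac14\rho\bigr),\qquad |dx|^2=-2\rho,\qquad \langle d\tau,-dx\rangle=-1-\tfrac12\rho.
\end{equation}
So, for $g_b$ and all nearby metrics, $\tau$ is a time function on $-1\leq x\leq x_1$, and $-x$ is one on $\frac12\leq x\leq x_1$. Near $\Sigma_1$ we have $U=O(e^{\beta\tau})$ as $\tau\to-\infty$.

We impose the gauge conditions
\begin{equation}\label{EqGauge}
 g^{ij}\bigl(\Gamma(g)-\Gamma(g_b)\bigr)^l_{ij}=0,\qquad g^{ij}\nabla^{g_b}_i\fa_j=0.
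\end{equation}
In the usual way \cite{Rin}, \eqref{EqEM} then reduces to a quasilinear wave system
\begin{equation}\label{EqRed}
 \mathcal P(U):=(g_b+u)^{ij}\nabla_i\nabla_jU-\mathcal F(U,\nabla U)=0,\qquad \mathcal F(0,0)=0,
\end{equation}
whose coefficients are independent of $s$. If the Cauchy data satisfy the constraints and \eqref{EqGauge}, then a solution of \eqref{EqRed} solves \eqref{EqEM} in their domain of dependence. One can achieve \eqref{EqGauge} on a spacelike hypersurface by an algebraic change of the normal derivatives of the normal components of $U$, which does not affect the geometric data. On $\Sigma_1$ this gives Cauchy data for \eqref{EqRed} of size $O(e^{\beta\tau})$.

\subsection{Solving from past infinity}

The next result combines two known ideas. One is the artificial horizon placed behind the Cauchy horizon in \cite{HV17}. The other is that sufficiently fast exponential decay overcomes a blue-shift, as in the scattering construction of \cite{DHR}. The point here is that the required rate is universal.

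\begin{prop}\label{PropInt}
There is $\beta_k$, depending only on $k$, such that for $\beta>\beta_k$ and sufficiently negative $\tau_0$, equation \eqref{EqRed} has a solution $U\in C^{k+3}$ on
\[
 \cN=\{-1<x\leq x_1,\ \tau<\tau_0\}
\]
which attains these Cauchy data and satisfies $|U|\leq Ce^{\beta\tau}$.
\end{prop}

\begin{proof}
On $\frac12\leq x\leq x_1$ we solve \eqref{EqRed} over a bounded interval of the time $-x$. The speed of propagation is bounded and the equation is invariant under translations in $s$. Cauchy stability thus gives a smooth solution $U_1=O(e^{\beta\tau})$ for $\tau\ll0$.

Choose a smooth function $\vartheta(x)$, vanishing for $x\geq-1$, such that $\rho=x+\vartheta$ satisfies $\rho\geq-2$ on $[-3,2]$ and $\rho(-3)=1$. Put
\[
 \tilde{\mathcal P}(U)=\mathcal P(U)-2\vartheta\nabla_x^2U.
\]
For small $U$, \eqref{EqUniv} and \eqref{EqCausal} show that this is a wave system on $-3\leq x\leq2$ with time function $\tau$, and that $x=-3$ is a spacelike future boundary.

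Let $\chi(x)$ vanish for $x\leq1$ and equal $1$ for $x\geq\frac32$. Then $\phi=\tilde{\mathcal P}(\chi U_1)=O(e^{\beta\tau})$ is supported in $1\leq x\leq\frac32$. Let $\chi_0(\tau)$ equal $1$ for $\tau\leq0$ and vanish for $\tau\geq1$. For large $n$, we solve
\[
 \tilde{\mathcal P}(\chi U_1+v_n)=\chi_0(\tau+n)\phi,\qquad v_n=0\ \text{ for }\tau\leq-n\text{ and for }x\geq\tfrac32.
\]
The last condition is consistent because $-x$ is a time function for $x\geq\frac12$.

Commute the equation with $\nabla^j$ for $j\leq m-1$, and use the gradient of $\tau$ as a multiplier. This gives an energy $\mathcal E(\tau)^2$ which is comparable to $\sum_{j\leq m}\|\nabla^jv_n\|_{L^2}^2$ on the level sets of $\tau$. The flux at $x=-3$ has the good sign. Consider the terms which are linear in $v_n$ and do not involve $U_1$. By \eqref{EqUniv}, they contribute at most $C_m\mathcal E$ to $\mathcal E'$, where $C_m$ \emph{depends only on $m$}. Apart from the forcing, every other term has an additional factor of $\chi U_1$ or $v_n$, or of their derivatives. Since $m\geq8$, Sobolev embedding gives
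\[
 \mathcal E'\leq C_m\mathcal E+C(\mathcal E+e^{\beta\tau})\mathcal E+Ce^{\beta\tau}
\]
as long as $\mathcal E$ is small. Here $C$ may depend on the black hole and on $U_1$, but not on $n$.

Set $\beta_k=C_m+1$. As long as $C(\mathcal E+e^{\beta\tau})\leq1$, Gr\"onwall's inequality yields $\mathcal E\leq Ce^{\beta\tau}/(\beta-\beta_k)$. By continuity, $v_n$ exists and obeys this bound for $\tau\leq\tau_0$, with $\tau_0$ independent of $n$. A subsequence converges in $C^{m-3}_{\mathrm{loc}}$ to a limit $v$. Then $U=\chi U_1+v$ solves $\tilde{\mathcal P}(U)=0$, and $\tilde{\mathcal P}=\mathcal P$ for $x\geq-1$.
\end{proof}

\subsection{The Cauchy horizon}

Equip $\cN$ with $g=g_b+u$ and $F=F_b+d\fa$, and shrink $\Sigma_1$ to its part in $\cN$. Let $\cD$ be the interior in $\cN$ of the future domain of dependence of $\Sigma_1$, and let $\CH$ be its boundary. The set $\cD$ contains the causal past of each of its points.

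We have $\{x>\frac12\}\subset\cD$, since $-x$ is a time function there and $|d\tau/dx|$ is bounded along causal curves. In $x<-\frac12$ the vector field $\pa_s$ is timelike, and its integral curves never meet $\Sigma_1$. Thus $\CH$ is a non-empty subset of $\{|x|\leq\frac12\}$. By standard causality theory \cite[\S6.5]{HE}, it is an achronal Lipschitz hypersurface, and each of its points is the future endpoint of a past inextendible null geodesic in $\CH$, called a generator. Along each generator $\tau\to-\infty$.

In $\cD$, the solution is smooth by propagation of regularity, and it solves \eqref{EqEM}. It is a globally hyperbolic development of the data on the acausal hypersurface $\Sigma_1\subset\cM$. By the maximality of $\cM$ \cite{CBG,Rin}, there is a smooth embedding $\iota\colon\cD\to\cM$ which fixes $\Sigma_1$ and preserves $(g,F)$.\footnote{Every compact piece of $\Sigma_1$ lies in a spacelike Cauchy hypersurface of $\cM$ \cite{BS}, so its development embeds into $\cM$. These embeddings are compatible by uniqueness.}

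\begin{lemma}\label{LemHaus}
If $q_n\in\cD$ converges to a point $q\in\CH$, then $\iota(q_n)$ has no limit in $\cM$.
\end{lemma}

\begin{proof}
Otherwise there is $q^+\in\cM$ with $\iota(q_n)\in I^-(q^+)$ for large $n$. Follow a generator from $q$ far into the past, and then follow a past directed timelike curve, which enters $\cD$ and reaches $\Sigma_1$. This produces points $z_j\in\Sigma_1\cap I^-(q)$ with $\tau(z_j)\to-\infty$, that is, with $t_*(z_j)\to\infty$.

Each $z_j$ lies in $I^-(q_n)$ for large $n$, and the connecting curve stays in $\cD$. So $z_j\in I^-(q^+)$ in $\cM$ for all $j$. Now $z_j$ can be reached from $\Sigma_0$ by a timelike curve which stays at a fixed radius in $(r_e,r_c)$ for a time $t_*(z_j)-O(1)$ and then falls in. The lengths of these curves are unbounded. This is impossible, since they lie in the compact set $J^-(q^+)\cap J^+(\Sigma_0)$ of a globally hyperbolic spacetime.
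\end{proof}

Gluing $\cN$ to $\cM$ along $\iota$ therefore extends $(g,F)$ in a $C^k$ manner across all of $\CH$. Beyond $\CH$, however, the artificial region may have spoiled the gauge conditions. To repair this we need some regularity of $\CH$.

\begin{lemma}\label{LemCone}
Let $q$ be an interior point of a generator. There are a coordinate ball $B$ around $q$ in the slice $\{\tau=\tau(q)\}$ and a closed convex cone $\mathcal C\subset\R^3$ with non-empty interior such that $\cZ=B\setminus\cD$ satisfies $(\cZ+\mathcal C)\cap B\subset\cZ$.
\end{lemma}

\begin{proof}
Take coordinates $(\tau,y)$ near $q$ in which $\pa_\tau$ is timelike. Then $\cD=\{\tau<\psi(y)\}$ for a Lipschitz function $\psi$. Where $\psi$ is differentiable, the tangent plane of $\CH$ contains the direction of a generator and no timelike vector. It is therefore the orthogonal complement of that direction.

Only one generator ends at $q$. Otherwise, since one of them continues past $q$, two points of $\CH$ would be joined by a broken null geodesic, contradicting achronality. As limits of generators are generators, the directions of the generators at nearby points converge to the one at $q$. So $d\psi$, where defined, has a limit at $y(q)$. This limit is non-zero, because the slice is spacelike. Choose $\mathcal C$ so that the limit is negative on $\mathcal C\setminus\{0\}$. On a small ball, $\psi$ then decreases in the directions of $\mathcal C$, and $\cZ=\{\psi\leq\tau(q)\}$.
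\end{proof}

\subsection{Restoring the constraints}

Let $\mathbf d=(h,\mathbf k,\mathbf E,\mathbf B)$ be the data induced by $(g,F)$ on $B$, with the magnetic field $\mathbf B$ regarded as a closed $2$-form. The constraint equations $\Psi(\mathbf d)=0$ hold on $B\setminus\cZ$. We correct the data on $\cZ$ using solution operators with conic support, as introduced by Mao and Tao \cite{MT}.

\begin{lemma}\label{LemConstr}
Near $q$ there is a solution $\mathbf d'$ of the constraint equations which agrees with $\mathbf d$ outside $\cZ$, and which has $h'\in H^{k+3}$, $\mathbf k',\mathbf E'\in H^{k+2}$ and $\mathbf B'=\mathbf B$.
\end{lemma}

\begin{proof}
After a linear change of coordinates and a dilation about $q$, we may assume that $B$ is the ball of radius $2$, that $\Lambda$ is as small as we wish, and that $\mathbf d$ is as close as we wish to trivial Euclidean data in the stated norms. Up to constant factors, the linearization of $\Psi$ at the trivial data is
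\[
 \Psi'(\dot h,\dot{\mathbf k},\dot{\mathbf E})=\bigl(\pa_i\pa_j(\dot h^{ij}-\delta^{ij}\tr\dot h),\ \pa_i(\dot{\mathbf k}^{ij}-\delta^{ij}\tr\dot{\mathbf k}),\ \pa_i\dot{\mathbf E}^i\bigr).
\]
The map $\dot h\mapsto\dot h-\delta\tr\dot h$ is invertible. Choose $\varkappa\in C^\infty(\Sph^2)$ with integral $1$ and support in $\mathcal C$, and set
\[
 \mathcal K^i=\varkappa(y/|y|)\,y^i/|y|^3,\qquad \mathcal K^{ij}=\mathcal K^iy^j.
\]
Then $\pa_i\mathcal K^{ij}=\mathcal K^j$, and $\pa_j\mathcal K^j$ is the Dirac mass at $0$. The maps
\[
 \phi\mapsto\mathcal K^{ij}*\phi,\qquad
 J\mapsto\mathcal K^i*J^j+\mathcal K^j*J^i-\pa_l(\mathcal K^{ij}*J^l),\qquad
 \phi\mapsto\mathcal K^i*\phi
\]
thus yield a right inverse $\mathcal S$ of $\Psi'$. Their kernels are homogeneous and smooth away from $0$, so they locally gain two, one and one derivatives respectively. By Lemma~\ref{LemCone}, if $\phi$ has compact support in $\cZ$, then $\mathcal S\phi$ vanishes on $B\setminus\cZ$.

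Let $\chi\in C_c^\infty(B)$ equal $1$ on the unit ball, and consider the map
\[
 \phi\mapsto-\chi\bigl(\Psi(\mathbf d+\mathcal S\phi)-\Psi'\mathcal S\phi\bigr)
\]
on the space of $\phi\in H^{k+1}$ with support in $\cZ\cap\operatorname{supp}\chi$. It preserves this space. It is a contraction of a small ball, since $\Psi(\mathbf d)$ is small and the derivative of $\Psi$ near $\mathbf d$ is close to $\Psi'$. For its fixed point, $\mathbf d'=\mathbf d+\mathcal S\phi$ satisfies $\Psi(\mathbf d')=0$ on the unit ball.
\end{proof}

\subsection{Proofs of Theorems~\ref{ThmExt} and \ref{ThmMain}}

Let $\beta_k$ be as in Proposition~\ref{PropInt}, and let $q$ and $\mathbf d'$ be as above. Choose Cauchy data for \eqref{EqRed} near $q$ which induce $\mathbf d'$ and satisfy \eqref{EqGauge}, keeping the lapse, the shift and the value of $\fa$ from $U$. Since $U$ already satisfies \eqref{EqGauge} in $\cD$, we can take these data to agree with those of $U$ outside $\cZ$. Local well-posedness in $H^{k+3}\times H^{k+2}$ gives a solution $U'$ of \eqref{EqRed} near $q$. The corresponding pair $(g',F')$ is $C^k$ and solves \eqref{EqEM}.

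The difference $U-U'$ satisfies a homogeneous linear wave equation for the metric $g$, with vanishing Cauchy data outside $\cZ$. Since $\cD$ contains the past of each of its points, $U'=U$ on $\cD\cap\{\tau\geq\tau(q)\}$ near $q$. Let $q'\in\CH$ be a point slightly to the future of $q$ on its generator. Let $\mathcal U\subset\{\tau>\tau(q)\}$ be a small ball around $q'$. Then $(g',F')=(g,F)$ on $\mathcal U\cap\cD$.

Glue $\mathcal U$ to $\cM$ by identifying $\mathcal U\cap\cD$ with its image under $\iota$. The resulting connected manifold is Hausdorff by Lemma~\ref{LemHaus}. It carries a $C^k$ solution of \eqref{EqEM}, and it contains the point $q'\notin\cM$. This proves Theorem~\ref{ThmExt}.

Finally, given $k$, choose $\delta$ in Theorem~\ref{ThmDecay} so small that $3/(10\delta(1+\delta))>\beta_k$. Then choose $\eps$ so small that Theorem~\ref{ThmDecay} applies and $\gamma>\beta_k\kappa_C$. A scaling, which preserves $\gamma/\kappa_C$, gives $\Lambda$ its prescribed value. All smooth data close enough in $H^s$ to those of $b_0$ then satisfy the hypotheses of Theorem~\ref{ThmExt}, and Theorem~\ref{ThmMain} follows. \qed

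\end{document}
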